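\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Isotropic invisibility cloaking]{\bf Perfect invisibility cloaking with isotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{invisibility cloaking, isotropic media, finite energy solutions, Calder\'on problem}

\begin{abstract}
We construct a perfect invisibility cloak with scalar material
parameters. It works in every dimension $n\geq2$, in any regular
isotropic background, and at all frequencies including zero. Its
conductivity is positive and finite almost everywhere, and lies in
weak $L^1$ together with its reciprocal. Finite energy solutions are
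shown to obey a hidden transmission condition, which decouples the
equation into the background problem and an interior problem. In the
plane the degree of singularity is optimal: a scalar conductivity with
the boundary energies of the homogeneous medium is identically one as
soon as either it or its reciprocal is integrable.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{perfect cloak} is a coating under which an arbitrary object
produces exactly the boundary measurements of the background medium.
This is more than shielding: a perfect conductor conceals its contents,
but is itself visible. Perfect cloaks were found by Greenleaf, Lassas
and Uhlmann \cite{GLU} in electrostatics and by Pendry {\it et al.}
\cite{PSS} in electromagnetism. They arise by blowing up a point and
pushing the background forward, and the resulting media are both
singular and anisotropic.

It is natural to ask whether the anisotropy can be avoided. Leonhardt's
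conformal device \cite{Leo} is isotropic, but is designed for ray
optics. Greenleaf {\it et al.} \cite{GKLU2} obtained isotropic cloaks by
homogenization, and laminated designs have been refined since (see
\cite{GL}), but these cloaks are approximate. In the plane, a scalar
conductivity $\gamma$ is determined by boundary measurements if $\gamma$
and $1/\gamma$ are bounded \cite{AP}, if
$\exp\exp(q(\gamma+1/\gamma))\in L^1$ for some $q>0$ \cite{ALP}, or if
$\log\gamma\in\dot H^1$ with zero trace \cite{NRT}. Astala, Lassas and
P\"aiv\"arinta \cite{ALP} placed the borderline for planar blow-up cloaks
between $L^1$ and weak $L^1$, by means of anisotropic examples. In three
and more dimensions, distinct bounded scalar conductivities with the same
measurements at zero frequency were constructed very recently
\cite{OAI,CJLT}. We know of no perfect isotropic cloak in the literature
on the planar problem, nor of one that works at all frequencies in any
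dimension.

In this paper we construct such a cloak for the equation
$-\nabla\cdot(\gamma\nabla u)-\omega^2\kappa u=f$, in every dimension
$n\geq2$ (Theorem~\ref{thm:cloak}). It is a single medium, independent of
the frequency and of the hidden object. At zero frequency it is also a
perfect cloak for the variational measurements of \cite{ALP,CJLT}, and
for the limit of its regular truncations (Theorem~\ref{thm:static}). The
distribution functions of $\gamma$ and $1/\gamma$ can be dominated by
that of any prescribed non-integrable function. We then show that in the
plane neither $\gamma$ nor $1/\gamma$ can be integrable
(Theorem~\ref{thm:border}). This determines the borderline of isotropic
invisibility in two dimensions.

Our starting point is the analysis of the planar cloak by Liu and Zhou
\cite{LZ}, who extended the finite energy solutions of \cite{GKLU}. At
distance $s$ from the cloaking interface their tensor has eigenvalues of
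order $1/s$ and $s$. The first imposes a hidden boundary condition on
every function of finite energy. The second lets a jump be approximated
at no cost in energy. Together they decouple the equation. We keep both
mechanisms but separate them in space: $1/s$ and $s$ become values of one
scalar function on disjoint small sets, repeated at all scales. The
resulting layer conducts perfectly along a family of curves and insulates
perfectly across it. These two properties survive a change of variables
without any tensor transformation law. Hence the blow-up map can lead the
curves around the object and leave the medium isotropic.

Anisotropic materials with these two properties are known in physics as
null, or transformation-invariant, media \cite{SH,ZLPZ}, and the idea of
guiding fields with them comes from there. It is also classical that a
weight with nowhere locally integrable reciprocal can lose its energy
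under relaxation (see \cite[Section 3.1]{FOT}). Our contribution is an
exact realization of a null medium by one scalar function. We do not
discuss cloaking by negative materials, for which see \cite{MN}.

Section~2 describes the measurements and builds the cloak. Section~3
studies its finite energy solutions. Section~4 proves the optimality in
the plane, and Section~5 discusses the limits of the results.

\section{Isotropic media and the cloaking device}

Let $n\geq2$, $m=n-1$, and let $\Omega\subset\R^n$ be a bounded Lipschitz
domain. Functions are real-valued except in Section~4. We write $|M|$ for
the Hilbert--Schmidt norm of a matrix and $|E|$ for the measure of a set.
We consider
\begin{equation}\label{eq:pde}
-\nabla\cdot(\gamma\nabla u)-\omega^2\kappa u=f\quad\mbox{in }\Omega,
\qquad\omega\geq0,
\end{equation}
where $\gamma$ is measurable, symmetric and positive definite almost
everywhere, and $\kappa\geq0$ is bounded. The medium
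$\{\Omega;\gamma,\kappa\}$ is \emph{isotropic} if $\gamma$ is scalar. It
is \emph{regular} if $\kappa$ and the eigenvalues of $\gamma$ lie between
two positive constants. In Sections~2 and~3 all media are regular near
$\partial\Omega$. Put
\[
\mathcal Q_\omega(u,\phi)=\int_\Omega
(\gamma\nabla u\cdot\nabla\phi-\omega^2\kappa u\phi)\,dx,\qquad
\|u\|^2=\int_\Omega(\gamma\nabla u\cdot\nabla u+\kappa u^2)\,dx .
\]

For a singular medium the meaning of a solution could depend on the class
of test functions, so we treat three classes at once. Let $X$ be one of
$W^{1,\infty}(\Omega)$, $H^1(\Omega)$, $W^{1,1}(\Omega)$. Let
$\mathscr T_X=\{u\in X;\ \|u\|<\infty\}$, and let $\mathscr H_X$ be its
completion. As in \cite{AtE}, the completion is abstract and closability
is not assumed. The form $\mathcal Q_\omega$ extends continuously to
$\mathscr H_X$. Let $f\in L^2$ be supported where the medium is regular.
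Following \cite{GKLU,LZ}, we call $u\in\mathscr H_X$ a \emph{finite
energy solution} of \eqref{eq:pde} if
\begin{equation}\label{eq:weak}
\mathcal Q_\omega(u,\phi)=\int_\Omega f\phi\,dx\quad
\mbox{for all $\phi\in\mathscr T_X$ vanishing near $\partial\Omega$.}
\end{equation}
Near $\partial\Omega$ such a solution is an ordinary $H^1$ solution. We
denote by $\mathcal C^\omega_X(\gamma,\kappa)$ the set of Cauchy data
$(u,\nu\cdot\gamma\nabla u)|_{\partial\Omega}$ of all solutions with
$f=0$. For a regular medium $\mathscr H_X=H^1(\Omega)$, and this set is
the graph of the Dirichlet-to-Neumann map whenever that map exists.

\begin{defn}\label{def:cloak}
Let $D\Subset\Omega$. A medium
$\{\Omega\setminus\bar D;\gamma_c,\kappa_c\}$ is a \emph{perfect cloak}
for $D$ in the regular background $\{\Omega;\gamma_b,\kappa_b\}$ if the
following holds. For every regular, possibly anisotropic, object
$\{D;\gamma_a,\kappa_a\}$, the medium $\{\Omega;\gamma_e,\kappa_e\}$
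formed by the object and the cloak satisfies
\[
\mathcal C^\omega_X(\gamma_e,\kappa_e)=\mathcal C^\omega_X(\gamma_b,\kappa_b)
\quad\mbox{for all $\omega\geq0$ and all three choices of $X$.}
\]
\end{defn}

The cloak is made from a weight on the torus $\T^m=\R^m/\mathbb Z^m$. Fix
a nonincreasing function $\beta:(0,1)\to[1,\infty)$ with
$\int_0^1\beta=\infty$. The model case is $\beta(s)=1/s$.

\begin{lem}\label{lem:weight}
There is a measurable $a:\T^m\to(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] $|\{a>t\}|+|\{a<1/t\}|\leq n|\{\beta>t\}|$ for $t\geq1$.
\item[(ii)] There are $\theta_k\in L^\infty(\T^m)$ such that
$\theta_k\to1$ in $H^{-1/2}(\T^m)$ and $\int\theta_k^2/a\to0$.
\item[(iii)] There are maps $\Xi_k:\R^m\to\R^m$, with $\Xi_k-\mathrm{id}$
periodic, and numbers $d_k>0$, $\ell_k\geq1$, such that
\[
|\Xi_k-\mathrm{id}|\leq d_k,\quad \mathrm{Lip}(\Xi_k)\leq\ell_k,\quad
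d_k\ell_k\to0,\quad\int_{\T^m}a|D\Xi_k|^2\to0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y=(0,1)^m$, let $y_*$ be its centre, and let $v_m$ be the volume of
the unit ball in $\R^m$. Put $A_0=1$. For $k\geq1$ we choose $\delta_k$,
$A_k$, $N_k$ in this order.

First take $0<\delta_k<2^{-k-1}$ so small that the radii defined by
$v_mr_k^m=\delta_k$ and $\bar r_k=2^{k+1}r_k$ satisfy
\begin{equation}\label{eq:small}
\bar r_k<1/4,\qquad m\delta_k+v_m\bar r_k^m\leq4^{-k}A_{k-1}^{-3}.
\end{equation}
Let $\beta_k$ be the $1$-periodic function equal to
$\min(\beta(2^ks),A_k)$ for $0<s<\delta_k$ and to $0$ for
$\delta_k\leq s\leq1$. Since $\beta$ is not integrable, we can take
$A_k\geq A_{k-1}$ so large that
\[
c_k:=\int_0^1\beta_k\geq k .
\]
Finally take an integer $N_k\geq4^kA_k^2$.

In $Y$ consider the wall $\{\min_iy_i<\delta_k\}$, the spot
$B(y_*,r_k)$, and the larger ball $B(y_*,\bar r_k)$, which does not meet
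the wall. Define
\[
a_k(y)=\frac1{\max_i\beta_k(y_i)}\ \mbox{ on the wall},\qquad
a_k(y)=\beta_k(v_m|y-y_*|^m)\ \mbox{ on the spot}.
\]
Extend these sets and $a_k$ periodically. Let $I_k$, $S_k$, $S_k^*$ be
the sets of $y\in\T^m$ for which $N_ky$ lies in a wall, a spot, a larger
ball, respectively. Put $G_k=I_k\cup S_k^*$ and
$Z_k=\bigcup_{l>k}G_l$. By \eqref{eq:small},
\begin{equation}\label{eq:GZ}
|G_k|\leq4^{-k}A_{k-1}^{-3},\qquad|Z_k|\leq4^{-k}A_k^{-3}.
\end{equation}
Let $a^{(0)}=1$, and let $a^{(k)}(y)$ equal $a_k(N_ky)$ on $I_k\cup S_k$
and $a^{(k-1)}(y)$ elsewhere. Then $0<a^{(k)}\leq A_k$ a.e. The sequence
$a^{(l)}$, $l\geq k$, is constant outside $Z_k$. It therefore has a
positive finite limit $a$ almost everywhere, and $a=a^{(k)}$ outside
$Z_k$.

(i) In one period, $|\{\beta_k>t\}|\leq2^{-k}|\{\beta>t\}|$. The $k$th
step contributes at most this measure to $\{a>t\}$, and at most $m$ times
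this measure to $\{a<1/t\}$. Summing over $k$ gives (i).

(ii) The function $\theta_k^0=c_k^{-1}a^{(k)}\chi_{S_k}$ has mean one and
period $1/N_k$ in each variable, and $0\leq\theta_k^0\leq A_k$. Its
Fourier coefficients are supported in $N_k\mathbb Z^m$, so
\[
\|\theta_k^0-1\|_{H^{-1/2}}\leq N_k^{-1/2}A_k\leq2^{-k}.
\]
Let $\theta_k=\theta_k^0(1-\chi_{Z_k})$. By \eqref{eq:GZ},
$\|\theta_k-\theta_k^0\|_{L^2}\leq2^{-k}$. Moreover
\[
\int\theta_k^2/a\leq c_k^{-2}\int_{S_k}a^{(k)}=1/c_k\to0 .
\]

(iii) Put $\xi_k(s)=c_k^{-1}\int_0^s\beta_k(N_k\sigma)\,d\sigma$ and
$\Xi_{k,k}(y)=(\xi_k(y_1),\dots,\xi_k(y_m))$. The function $\xi_k$ is
monotone and fixes the multiples of $1/N_k$. Hence
$|\Xi_{k,k}-\mathrm{id}|\leq\sqrt m/N_k$ and
$\mathrm{Lip}(\Xi_{k,k})\leq A_k$. Where $\xi_k'(y_i)\neq0$ we have
$a^{(k)}(y)\leq1/\beta_k(N_ky_i)$. Thus
\begin{equation}\label{eq:first}
\int a^{(k)}|D\Xi_{k,k}|^2\leq m/c_k .
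\end{equation}

This map must now be flattened on all later spots. Let $\Pi_l$ be the
identity outside $S_l^*$. On a ball of $S_l^*$ with centre $y'$, write
$r=r_l/N_l$ and $\bar r=\bar r_l/N_l$, and set
\[
\Pi_l(y'+se)=y'+\frac{\bar r\,(s-r)_+}{\bar r-r}\,e,\qquad
|e|=1,\ 0\leq s\leq\bar r .
\]
Then $\Pi_l$ collapses each ball of $S_l$ to its centre,
$\mathrm{Lip}(\Pi_l)\leq1+2^{-l}$, and $|\Pi_l-\mathrm{id}|\leq1/N_l$.
Define $\Xi_{k,l}=\Xi_{k,l-1}\circ\Pi_l$ for $l>k$. These maps satisfy
\[
\mathrm{Lip}(\Xi_{k,l})\leq\ell_k:=3A_k,\qquad
|\Xi_{k,l}-\mathrm{id}|\leq d_k:=(\sqrt m+1)4^{-k}A_k^{-2}.
\]
Since $|\Xi_{k,l}-\Xi_{k,l-1}|\leq\ell_k/N_l$, they converge uniformly as
$l\to\infty$ to a map $\Xi_k$ with the same bounds. Clearly
$d_k\ell_k\to0$.

Outside $G_l$, neither the weight nor the map changes at step $l$. On
$S_l$ we have $D\Xi_{k,l}=0$. On $G_l\setminus S_l$ we have
$a^{(l)}\leq A_{l-1}$ and $|D\Xi_{k,l}|^2\leq9mA_{l-1}^2$. By
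\eqref{eq:GZ},
\[
\int a^{(l)}|D\Xi_{k,l}|^2\leq\int a^{(l-1)}|D\Xi_{k,l-1}|^2+9m4^{-l}.
\]
Outside $Z_l$ we have $a=a^{(l)}$ and $\Xi_k=\Xi_{k,l}$, so the
derivatives agree a.e.\ there. Together with \eqref{eq:first} this gives
\[
\int_{\T^m\setminus Z_l}a|D\Xi_k|^2\leq m/k+3m4^{-k}.
\]
Letting $l\to\infty$ proves (iii).
\end{proof}

We turn to the geometry. Let $D\Subset\Omega$ be open and convex. Any set
contained in $D$ will be hidden with it. Fix $z_0\in D$ and write
$D_r=z_0+r(D-z_0)$. Choose $1<\rho<\rho'$ such that
$P:=D_{\rho'}\Subset\Omega$; the number $\rho'$ may be as close to $1$ as
we wish. Place the origin at a point of $P\setminus\bar D_\rho$, and take
$\lambda\in(0,1)$ so small that $\lambda\bar P\cap\bar D_\rho=\emptyset$.
Put
\[
\Sigma=\partial P,\qquad L=P\setminus\lambda\bar P\supset\bar D_\rho .
\]
The map $(p,t)\mapsto tp$ is bi-Lipschitz from $\Sigma\times[\lambda,1]$
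onto $\bar L$. Let $p_0\in\Sigma$ be the point whose ray contains $z_0$.

The blow-up map $F:\bar L\setminus\{z_0\}\to\bar L\setminus\bar D$ is the
identity outside $D_\rho$, and
\[
F(z_0+re)=z_0+\big(1+(1-\rho^{-n})r^n\big)^{1/n}e,\qquad
z_0+e\in\partial D,\quad0<r\leq\rho .
\]
It is a locally bi-Lipschitz homeomorphism. Its Jacobian in $D_\rho$ is
the constant $1-\rho^{-n}$.

Fix a homeomorphism $\psi:Y\to\Sigma\setminus\{p_0\}$ which is Lipschitz
and locally bi-Lipschitz. To obtain one, map $Y$ radially onto a ball,
then onto a punctured sphere by geodesic polar coordinates, and then
radially onto $\Sigma\setminus\{p_0\}$. Set
\[
\Psi(y,t)=F(t\psi(y)),\qquad y\in Y,\quad\lambda\leq t\leq1 .
\]
The map $\Psi$ is bi-Lipschitz on $K\times[\lambda,1]$ for each compact
$K\subset Y$. It has bounded Jacobian and covers $\bar L\setminus\bar D$
up to a null set. The curves $t\mapsto\Psi(y,t)$ join $\lambda\psi(y)$ to
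$\psi(y)$ and avoid $\bar D$.

Given a regular isotropic background $\{\Omega;\gamma_b,\kappa_b\}$,
define
\begin{equation}\label{eq:medium}
(\gamma_c,\kappa_c)(x)=
\begin{cases}
(\gamma_b(x),\kappa_b(x)),&x\in\Omega\setminus\bar P,\\
(a(y),0),&x=\Psi(y,t)\in L\setminus\bar D,\\
\big(\lambda^{2-n}\gamma_b(x/\lambda),\lambda^{-n}\kappa_b(x/\lambda)\big),
&x\in\lambda P.
\end{cases}
\end{equation}
Thus $\lambda P$ holds a miniature copy of the background in $P$, and the
layer $L\setminus\bar D$ connects this copy to the exterior.

\begin{thm}\label{thm:cloak}
The isotropic medium \eqref{eq:medium} is a perfect cloak for $D$ in the
background $\{\Omega;\gamma_b,\kappa_b\}$. It is regular outside the layer
$L\setminus\bar D$, and
\begin{equation}\label{eq:distr}
|\{x\in L\setminus\bar D;\ \gamma_c(x)>t\mbox{ or }\gamma_c(x)<1/t\}|
\leq C|\{\beta>t\}|,\qquad t\geq1 .
\end{equation}
In particular, if $\beta(s)=1/s$, then $\gamma_c$ and $1/\gamma_c$ belong
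to weak $L^1$, and to $L^p$ for every $p<1$.
\end{thm}

\section{Finite energy solutions for the isotropic cloak}

Fix an object $\{D;\gamma_a,\kappa_a\}$ and a class $X$. In this section
$\mathscr T_X$, $\mathscr H_X$ and $\mathcal Q_\omega$ refer to the
extended medium. For a function $u$ on $\Omega$ put
\[
\tilde u(x)=u(x)\ \mbox{ for }x\in\Omega\setminus\bar P,\qquad
\tilde u(x)=u(\lambda x)\ \mbox{ for }x\in P .
\]
Let $\mathcal Q^L_\omega$ be the part of $\mathcal Q_\omega$ obtained by
integrating over $L$. Let $\mathscr N_X$ be the completion of
$\{u|_L;\ u\in\mathscr T_X\}$ in the corresponding part of the norm.
Restriction to $D$ is a bounded map from $\mathscr N_X$ to $H^1(D)$.

\begin{thm}\label{thm:decouple}
The map $u\mapsto(\tilde u,u|_L)$ extends from $\mathscr T_X$ to an
isomorphism of $\mathscr H_X$ onto $H^1(\Omega)\oplus\mathscr N_X$. Let
$f\in L^2(D)$. A pair $(v,w)$ is a finite energy solution with source $f$
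if and only if
\begin{gather}
-\nabla\cdot(\gamma_b\nabla v)-\omega^2\kappa_bv=0\quad\mbox{in }\Omega,
\label{eq:outer}\\
\mathcal Q^L_\omega(w,\phi)=\int_Df\phi\,dx\quad
\mbox{for all }\phi\in\mathscr N_X.\label{eq:inner}
\end{gather}
\end{thm}

Theorem~\ref{thm:cloak} follows at once.

\begin{proof}[Proof of Theorem~\ref{thm:cloak}]
Near $\partial\Omega$ the extended medium is the background, and a
solution $(v,w)$ coincides with $v$. Its Cauchy data are therefore those
of a solution of \eqref{eq:outer}. Conversely, if $v$ solves
\eqref{eq:outer}, then $(v,0)$ is a finite energy solution with $f=0$. So
the two sets of Cauchy data agree for every $\omega$. The estimate
\eqref{eq:distr} follows from Lemma~\ref{lem:weight}(i), because $\Psi$
has bounded Jacobian.
\end{proof}

Theorem~\ref{thm:decouple} rests on two lemmata. The first gives the
hidden transmission condition $u(p)=u(\lambda p)$ for $p\in\Sigma$.

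\begin{lem}\label{lem:short}
{\rm(i)} Let $g\in H^{1/2}(\Sigma)$ satisfy
$\int_Ka|g\circ\psi|^2<\infty$ for every compact $K\subset Y$. Then
$g=0$.

{\rm(ii)} If $u\in W^{1,1}(\Omega)$ and
$\int_\Omega\gamma_e\nabla u\cdot\nabla u<\infty$, then
$\tilde u\in H^1(\Omega)$.
\end{lem}

\begin{proof}
(i) For $\phi\in C_c^\infty(Y)$, the function $\phi\,(g\circ\psi)$ belongs
to $H^{1/2}(\T^m)$. By Lemma~\ref{lem:weight}(ii),
\[
\Big|\int\phi\,(g\circ\psi)\Big|
=\lim_k\Big|\int\theta_k\phi\,(g\circ\psi)\Big|
\leq\lim_k\Big(\int\frac{\theta_k^2}{a}\Big)^{1/2}
\Big(\int a\phi^2|g\circ\psi|^2\Big)^{1/2}=0 .
\]

(ii) The medium is regular outside $L$. Hence $\tilde u$ is in $H^1$ on
each of $P$ and $\Omega\setminus\bar P$, and its jump
$g(p)=u(p)-u(\lambda p)$ belongs to $H^{1/2}(\Sigma)$. For a.e.\ $y\in Y$,
\[
g(\psi(y))=\int_\lambda^1\partial_t(u\circ\Psi)(y,t)\,dt .
\]
Apply the Cauchy--Schwarz inequality, multiply by $a(y)$ and change
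variables. This gives
\begin{equation}\label{eq:jump}
\int_Ka|g\circ\psi|^2\,dy\leq C_K\int_{L\setminus D}\gamma_c|\nabla u|^2\,dx ,
\end{equation}
where $C_K$ depends only on $K$ and $\Psi$, and not on the weight. By (i),
the jump vanishes.
\end{proof}

The second lemma shows that the layer imposes no other constraint on
$\tilde u$ and adds no energy.

\begin{lem}\label{lem:insulate}
For $v\in H^1(\Omega)$ there are $u_k\in H^1(\Omega)$, with $u_k=v$ near
$\partial\Omega$ and $u_k=0$ in $D$, such that
\[
\tilde u_k\to v\ \mbox{ in }H^1(\Omega),\qquad
\int_{L\setminus D}\gamma_c|\nabla u_k|^2\,dx\to0 .
\]
If $v$ is Lipschitz, so are the $u_k$.
\end{lem}

\begin{proof}
We first mollify $v$ near $\Sigma$. We then multiply it by
$1-\eta_\varepsilon$, where
\[
\eta_\varepsilon(x)=\min\Big\{1,
\frac{(\log(\varepsilon/|x-p_0|))_+}{\log(1/\varepsilon)}\Big\}.
\]
Since $n\geq2$, we have $\eta_\varepsilon\to0$ in $H^1$. Both operations
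change $v$ arbitrarily little in $H^1$, leave it unchanged near
$\partial\Omega$, and preserve Lipschitz continuity. By a diagonal
argument, we may thus assume that $v$ is Lipschitz near $\Sigma$ and
vanishes near $p_0$.

Then $g=v\circ\psi$ is Lipschitz with compact support in $Y$. Extend it by
zero to $\R^m$ and put $g_k=g\circ\Xi_k$. For large $k$ the $g_k$ are
supported in a fixed compact set $K\subset Y$. By
Lemma~\ref{lem:weight}(iii),
\[
|g_k-g|\leq Cd_k,\qquad\mathrm{Lip}(g_k)\leq C\ell_k,\qquad
\int_Ya|\nabla g_k|^2\to0 .
\]
Let $e_k=(g_k-g)\circ\psi^{-1}$, with $e_k(p_0)=0$. Let $s_k=d_k/\ell_k$
and
\[
E_k(tp)=e_k(p)\,(1-|t-1|/s_k)_+,\qquad p\in\Sigma,\quad t\geq0 .
\]
The function $E_k$ has Lipschitz constant at most $C\ell_k$, and its
support has measure at most $Cs_k$. Hence
$\|E_k\|_{H^1}^2\leq Cd_k\ell_k\to0$. The function $v_k=v+E_k$ satisfies
$v_k\circ\psi=g_k$. Define
\[
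u_k(x)=
\begin{cases}
v_k(x),&x\in\Omega\setminus\bar P,\\
g_k(y),&x=\Psi(y,t),\\
v_k(x/\lambda),&x\in\lambda P,
\end{cases}
\]
and let $u_k=0$ at the remaining points of $\bar L$. Since $g_k$ is
supported in $K$, the function $u_k$ vanishes near $\bar D$ and is
Lipschitz on $\bar L$. The traces match on $\Sigma$ and on
$\lambda\Sigma$, and $\tilde u_k=v_k$. Finally, $\Psi$ is bi-Lipschitz on
$K\times[\lambda,1]$, so
\[
\int_{L\setminus D}\gamma_c|\nabla u_k|^2\,dx\leq
C_K\int_Ya|\nabla g_k|^2\,dy\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decouple}]
Let $\mathcal Q^b_\omega$ be the form of the background, and give
$H^1(\Omega)$ the norm of the background. By Lemma~\ref{lem:short} and the
scaling in \eqref{eq:medium},
\begin{equation}\label{eq:split}
\mathcal Q_\omega(u,\phi)=\mathcal Q^b_\omega(\tilde u,\tilde\phi)
+\mathcal Q^L_\omega(u,\phi),\qquad u,\phi\in\mathscr T_X .
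\end{equation}
The squared norm splits in the same way. So $u\mapsto(\tilde u,u|_L)$
embeds $\mathscr H_X$ isometrically in $H^1(\Omega)\oplus\mathscr N_X$.
Recall that $\kappa_c=0$ in $L\setminus\bar D$. Lemma~\ref{lem:insulate}
therefore shows that the range contains $(v,0)$ for every Lipschitz $v$,
and hence for every $v\in H^1(\Omega)$. By subtraction it contains
$(0,u|_L)$ for every $u\in\mathscr T_X$. Thus the embedding is onto.

Next we identify the closure of the test functions in \eqref{eq:weak}. It
is contained in $H^1_0(\Omega)\oplus\mathscr N_X$. By
Lemma~\ref{lem:insulate}, applied to $v\in C_c^\infty(\Omega)$, it
contains $H^1_0(\Omega)\oplus\{0\}$. If $u\in\mathscr T_X$, and
$\chi\in C_c^\infty(\Omega)$ equals $1$ near $\bar P$, then $\chi u$ is a
test function, so the closure also contains $(0,u|_L)$. It is therefore
equal to $H^1_0(\Omega)\oplus\mathscr N_X$. By \eqref{eq:split}, the
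equation \eqref{eq:weak} is equivalent to the pair \eqref{eq:outer},
\eqref{eq:inner}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:decouple} shows that a source inside $D$ is invisible as
well. The form $\mathcal Q^L_\omega$ differs from the inner product of
$\mathscr N_X$ by $(1+\omega^2)\int_D\kappa_aw\phi$, which is compact by
Rellich's theorem. So \eqref{eq:inner} obeys the Fredholm alternative, and
it is uniquely solvable for all $\omega$ outside a discrete set.
\end{rem}

At zero frequency there are two further ways to define the measurements,
neither of which involves a completion. One is the boundary energy
\[
Q^X_\gamma(h)=\inf\Big\{\int_\Omega\gamma\nabla u\cdot\nabla u\,dx;\
u\in X,\ u|_{\partial\Omega}=h\Big\},\qquad h\in H^{1/2}(\partial\Omega),
\]
where $h$ is taken Lipschitz if $X=W^{1,\infty}$. The case $X=W^{1,1}$ is
the definition used in \cite{ALP,CJLT}. We omit the superscript when
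$X=H^1$. The other way is to pass to the limit through regular media.

\begin{thm}\label{thm:static}
{\rm(i)} $Q^X_{\gamma_e}=Q_{\gamma_b}$ for all three choices of $X$.

{\rm(ii)} Let $\varepsilon_k\to0^+$ and $M_k\to\infty$ be arbitrary. Let
$\gamma_k$ be the regular conductivity obtained from $\gamma_e$ by
replacing $a$ with $\hat a_k=\min(\max(a,\varepsilon_k),M_k)$. Then
$Q_{\gamma_k}(h)\to Q_{\gamma_b}(h)$ for every Lipschitz $h$.
\end{thm}

\begin{proof}
(i) By Lemma~\ref{lem:short}, a competitor $u$ has energy at least
$\int\gamma_b|\nabla\tilde u|^2\geq Q_{\gamma_b}(h)$.
Lemma~\ref{lem:insulate} gives the reverse inequality.

(ii) Since $\hat a_k\leq a+\varepsilon_k$, part (i) gives
$\limsup Q_{\gamma_k}(h)\leq Q_{\gamma_b}(h)$. Let $u_k$ be the minimizer
for $\gamma_k$, and pass to a subsequence along which the lower limit is
attained. By the maximum principle and the energy bound, $\tilde u_k$ is
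bounded in $H^1(\Omega\setminus\Sigma)$. We may assume that it converges
weakly there to some $v$. We may also assume that the jumps $g_k$ of
$\tilde u_k$ converge a.e.\ on $\Sigma$ to the jump $g$ of $v$. By
\eqref{eq:jump} with the weight $\hat a_k$, the integrals
$\int_K\hat a_k|g_k\circ\psi|^2$ are bounded. Fatou's lemma and
Lemma~\ref{lem:short}(i) give $g=0$. Hence $v\in H^1(\Omega)$, and
\[
\liminf Q_{\gamma_k}(h)\geq\int_\Omega\gamma_b|\nabla v|^2\geq
Q_{\gamma_b}(h).\qedhere
\]
\end{proof}

\begin{rem}\label{rem:smooth}
By Lemma~\ref{lem:short}(i), $a$ is not integrable on any open set. A
$C^1$ function of finite energy therefore has zero gradient throughout the
layer. This is why the smooth test functions of \cite{LZ} are replaced
here by Lipschitz or Sobolev ones. Theorem~\ref{thm:static}(ii) shows that
this choice agrees with regularization by truncation, in whatever order
the two truncations are removed.
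\end{rem}

\section{The borderline of isotropic invisibility in the plane}

The cloak \eqref{eq:medium} has both degeneracy and blow-up
singularities, and neither is integrable. In the plane this cannot be
avoided.

\begin{thm}\label{thm:border}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Let
$\gamma:\Omega\to(0,\infty)$ be measurable, with $Q_\gamma=Q_1$ on
$H^{1/2}(\partial\Omega)$. If $\gamma\in L^1(\Omega)$ or
$1/\gamma\in L^1(\Omega)$, then $\gamma=1$ almost everywhere.
\end{thm}

Applied with the object $\gamma_a=2$, this excludes an isotropic cloak in
the homogeneous background with $\gamma_c\in L^1$ or with
$1/\gamma_c\in L^1$. So the condition $\int_0^1\beta=\infty$ is necessary
as well as sufficient for the existence of a planar isotropic cloak as in
Theorem~\ref{thm:static}(i) with the bound \eqref{eq:distr}.

We identify $\R^2$ with $\mathbb C$ and write $B$ for the unit disc. After
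a dilation, $\bar\Omega\subset\{|z|<1/2\}$. Extend $\gamma$ by $1$. The
boundary energy on $B$ is the infimum of
$\int_{B\setminus\Omega}|\nabla u|^2+Q_\gamma(u|_{\partial\Omega})$ over
$u\in H^1(B)$ with the given trace. So $Q_\gamma=Q_1$ holds on $B$ too,
and from now on $\Omega=B$. For any conductivity $\gamma'$ equal to $1$ in
$\{|z|>1/2\}$, a competitor supported in that annulus gives
\begin{equation}\label{eq:bound}
Q_{\gamma'}(h)\leq C\|h\|_{H^{1/2}}^2 .
\end{equation}

Let $\gamma_k$ be regular scalar conductivities equal to $1$ in
$\{|z|>1/2\}$. Let $T_kh$ be the solution of
$\nabla\cdot(\gamma_k\nabla u)=0$ with trace $h$, extended
complex-linearly in $h$. We call the sequence $(\gamma_k)$
\emph{admissible} if, for every real $h\in C^\infty(\partial B)$,
\[
Q_{\gamma_k}(h)\to Q_1(h)\quad\mbox{and}\quad
\gamma_k^{1/2}\nabla T_kh\ \mbox{ converges in }L^2(B).
\]
For real $h$, let $V_kh$ be the stream function defined by
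$\nabla V_kh=\gamma_kJ\nabla T_kh$, where $J$ is the rotation by $\pi/2$.
Let $H$ be the harmonic extension of $h$ and $H^*$ its conjugate. We
normalize $V_kh$ and $H^*$ to have mean zero on $\partial B$. For an
admissible sequence,
\begin{equation}\label{eq:conj}
V_kh-H^*\to0\quad\mbox{in }C^\infty(\partial B),
\end{equation}
uniformly over families of smooth $h$ that are compact in
$C(\partial B)$. To see this, note that $T_kh-H$ is harmonic in
$\{1/2<|z|<1\}$, vanishes on $\partial B$, and is bounded by $2\max|h|$.
By reflection, each of its derivatives on $\partial B$ is bounded by a
constant times $\max|h|$. Its normal derivative tends to zero weakly by
polarization, and hence in $C^\infty(\partial B)$, with the stated
uniformity. This normal derivative is the tangential derivative of
$V_kh-H^*$.

\begin{lem}\label{lem:adm}
There are $M_k\geq k$ such that $\gamma_k=\min(\max(\gamma,1/k),M_k)$ is
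an admissible sequence. If $(\gamma_k)$ is admissible, so is
$(1/\gamma_k)$.
\end{lem}

\begin{proof}
Fix $k$ and $h$. As $M\to\infty$, the minimizers for
$\min(\max(\gamma,1/k),M)$ are bounded in $H^1$ by \eqref{eq:bound}. By
weak lower semicontinuity and monotone convergence, their energies
increase to $Q_{\max(\gamma,1/k)}(h)\geq Q_\gamma(h)$. Let $(h_i)$ be dense
in $H^{1/2}(\partial B)$, and choose $M_k\geq k$ so that
$Q_{\gamma_k}(h_i)\geq Q_\gamma(h_i)-1/k$ for $i\leq k$. Since
$\gamma_k\leq\gamma+1/k$, we also have
$\limsup Q_{\gamma_k}(h)\leq Q_\gamma(h)$. By \eqref{eq:bound},
$Q_{\gamma_k}(h)\to Q_\gamma(h)=Q_1(h)$ for all $h$.

Let $u\in H^1(B)$ have trace $h$ and energy at most
$Q_\gamma(h)+\delta$. By dominated convergence,
$\gamma_k^{1/2}\nabla u\to\gamma^{1/2}\nabla u$ in $L^2$. Moreover,
\[
\limsup_k\int\gamma_k|\nabla u-\nabla T_kh|^2
=\limsup_k\Big(\int\gamma_k|\nabla u|^2-Q_{\gamma_k}(h)\Big)\leq\delta .
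\]
As $\delta$ is arbitrary, $\gamma_k^{1/2}\nabla T_kh$ is a Cauchy sequence
in $L^2$.

For the last assertion, $V_kh$ solves the equation with conductivity
$1/\gamma_k$, and $\gamma_k^{-1/2}\nabla V_kh=J\gamma_k^{1/2}\nabla T_kh$
converges in $L^2$. By \eqref{eq:conj} and \eqref{eq:bound}, $V_kh$ differs
from the solution with trace $H^*$ by a function whose energy tends to
zero. Finally, $Q_1(H^*)=Q_1(h)$, and every smooth function on
$\partial B$ is of the form $H^*+\mathrm{const}$.
\end{proof}

The next lemma adapts the argument of Gleason \cite{Gle} and of Kahane and
\.Zelazko \cite{KZ} for multiplicative functionals. Write $U_k=T_k(z)$.

\begin{lem}\label{lem:mult}
If $(\gamma_k)$ is admissible, then $T_k(z^j)-U_k^j\to0$ uniformly in
$\bar B$ for each integer $j\geq1$.
\end{lem}

\begin{proof}
Fix $R>0$. For $|\zeta|\leq R$ and $c\in\mathbb C$, let
$h=\mathrm{Re}(ce^{\zeta z})$ and
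\[
f_c=T_kh+iV_kh+i\,\mathrm{Im}\,c .
\]
The function $f_c$ is quasiregular in $B$, continuous in $\bar B$, and
real-linear in $c$. By \eqref{eq:conj}, $f_c\to ce^{\zeta z}$ on
$\partial B$, uniformly for $|c|=1$ and $|\zeta|\leq R$. So for large $k$
its boundary values do not vanish and have winding number zero. A
quasiregular map is a holomorphic function of a sense-preserving
homeomorphism \cite[Chapter 5]{AIM}, so the argument principle applies.
Hence $f_c$ has no zero in $\bar B$ when $c\neq0$.

For fixed $x\in\bar B$, the real-linear map $c\mapsto f_c(x)$ is therefore
injective, and hence onto $\mathbb C$. Its real part is
$\mathrm{Re}\big(c\,T_k(e^{\zeta z})(x)\big)$. It follows that
$T_k(e^{\zeta z})(x)\neq0$ for all $x\in\bar B$ and $|\zeta|\leq R$, once
$k$ is large.

Let $x_k\in\bar B$ be arbitrary. The entire functions
$\zeta\mapsto T_k(e^{\zeta z})(x_k)$ equal $1$ at $\zeta=0$, and are
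bounded by $e^{|\zeta|}$ by the maximum principle. By Hurwitz's theorem,
every subsequential limit is free of zeros. Being of exponential type, it
equals $e^{\alpha\zeta}$ for some $\alpha\in\mathbb C$. Comparing Taylor
coefficients gives $T_k(z^j)(x_k)-U_k(x_k)^j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Take the sequence of Lemma~\ref{lem:adm}. If necessary, replace $\gamma$
and $\gamma_k$ by their reciprocals. We then have an admissible sequence
with $\gamma_k\to\gamma$ a.e., $1/\gamma\in L^1$ and
$1/\gamma_k\leq1+1/\gamma$. In particular
$\gamma_k^{-1/2}\to\gamma^{-1/2}$ in $L^2$. Hence, for smooth $h$, the
functions $T_kh$ converge in $W^{1,1}(B)$ to some $Th$, and
\begin{equation}\label{eq:strong}
\gamma_k^{1/2}\nabla T_kh\to\gamma^{1/2}\nabla Th\quad\mbox{in }L^2(B).
\end{equation}
Put $U=T(z)$. Then $|U|\leq1$, and $T(z^j)=U^j$ by Lemma~\ref{lem:mult}.

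Below, the dot product is complex-bilinear. By \eqref{eq:strong} and
polarization,
\[
\int_B\gamma\nabla U^j\cdot\nabla\bar U^l=\int_B\nabla z^j\cdot\nabla\bar z^l,
\qquad j,l\geq1 .
\]
Polynomials in $z$ and $\bar z$ are dense in $C(\bar B)$, so the chain
rule gives
\begin{equation}\label{eq:trace}
\int_B\gamma\,\phi(U)\,\nabla U\cdot\nabla\bar U=2\int_B\phi,\qquad
\phi\in C(\bar B).
\end{equation}
Next let $\phi\in C_c^\infty(B)$. Test the equation for $T_k(z^j)$ with
$\phi(U_k)\in H^1_0(B)$, and let $k\to\infty$ using \eqref{eq:strong}.
This gives $\int\gamma\nabla U^j\cdot\nabla(\phi(U))=0$. Use this identity
for $j=2$, and for $j=1$ with $z\phi$ in place of $\phi$. Subtracting, we
obtain
\begin{equation}\label{eq:tracefree}
\int_B\gamma\,\phi(U)\,\nabla U\cdot\nabla U=0 .
\end{equation}

Regard $U$ as a map into $\R^2$. The identities \eqref{eq:trace} and
\eqref{eq:tracefree} say that $U$ pushes the matrix measure
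$\gamma\,DU\,DU^T\,dx$ forward to the identity matrix times Lebesgue
measure on $B$. Let $E\subset B$ be a compact set on which $U$ is
Lipschitz, and let $e$ be a unit vector. By the area formula,
\[
\int_E\gamma|DU^Te|^2\leq|U(E)|\leq\int_E|\det DU| .
\]
Countably many such sets cover $B$ up to a null set, and the inequality
applies to all their compact subsets. Therefore
\begin{equation}\label{eq:matrix}
\gamma\,DU\,DU^T\leq|\det DU|\,I\quad\mbox{a.e.\ in }B .
\end{equation}

By a theorem of Alessandrini and Nesi \cite{AN}, a pair of solutions for a
regular planar conductivity, whose boundary values are the identity map of
$\partial B$, is a sense-preserving homeomorphism of $B$. Thus
$\det DU_k\geq0$ a.e., and $\int_B\det DU_k=\pi$. Along a subsequence
$DU_k\to DU$ a.e. By Fatou's lemma, $\det DU\geq0$ and
$\int_B\det DU\leq\pi$.

The trace of the left side of \eqref{eq:matrix} has integral $2\pi$ by
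\eqref{eq:trace}, and the trace of the right side has integral at most
$2\pi$. So equality holds in \eqref{eq:matrix} almost everywhere. In
particular $DU$ is conformal with nonnegative determinant, that is,
$\bar\partial U=0$. The function $U-z\in W^{1,1}_0(B)$, extended by zero,
is then entire by Weyl's lemma. Hence $U=z$, and equality in
\eqref{eq:matrix} gives $\gamma=1$.
\end{proof}

\section{Discussion}

Anisotropy is not needed for perfect cloaking. The hidden condition and
the decoupling that \cite{LZ} derived from the two eigenvalues of a tensor
can both be produced by one scalar function. It lies in weak $L^1$, as
does the standard planar cloak. The price is paid elsewhere. The
singularities are dense in a layer, which may be arbitrarily thin, and are
not confined to an interface. As Remark~\ref{rem:smooth} explains, smooth
test functions are then inadequate. Moreover $\kappa_c=0$ in the layer,
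which in acoustic terms is incompressible. This plays no role in
electrostatics, but at positive frequencies the cloak is an idealization
with infinite propagation speed. Restrictions on physically passive
broadband cloaks are studied in \cite{CMW}.

We have not decided whether an isotropic cloak for all frequencies can
have $\kappa_c>0$ almost everywhere. Theorem~\ref{thm:border} is proved
for the plane, the homogeneous background and $H^1$ competitors. We make
no claim that \eqref{eq:distr} is optimal when $n\geq3$.

\end{document}
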